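\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\def\Q{\mathbf Q}
\def\P{\mathcal P}
\def\m{\mathbf m}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\centerline{\LARGE\bf Baxter's Q-operator and the exact}
\vskip 0.4cm
\centerline{\LARGE\bf spectrum of the sinh-Gordon model}
\vskip 1.5cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} We study the Q-operator of the periodic chain built from the elliptic beta integral. It is the transfer matrix of a lattice model with positive weights and continuous spins. We prove that its eigenvectors are labelled by the occupation numbers of bosonic modes, and that every eigenvalue obeys thermodynamic Bethe ansatz equations with real rapidities. This gives the free energy and the spectral gap of the lattice model. In the scaling limit the whole spectrum converges, in every volume, to the one predicted for the sinh-Gordon field theory by Al.~Zamolodchikov, Lukyanov and Teschner. We also prove that the limiting equations have exactly one solution for each state, and that the resulting partition function is invariant under the exchange of space and time.

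\newpage
{\small\tableofcontents}

\section{Introduction}

In \cite{D} Baxter's Q-operator of the XXX chain is assembled from elementary blocks which exchange the parameters of Lax operators, and the Baxter equation is read off from a triangular matrix. On lowest weight modules the eigenvalues are polynomials, and one recovers the Bethe ansatz. The method is really needed for models without a pseudovacuum, where the eigenvalues are transcendental. The basic example is the sinh-Gordon quantum field theory.

Its levels on a circle are expected to be given by the thermodynamic Bethe ansatz (TBA). Let $r>0$ be the circumference in units of the inverse mass and $0<b<1$ the coupling. Put
$$
\gamma=\frac{\pi b^2}{1+b^2}\ ;\quad a=\frac\pi2-\gamma\ ;\quad
\P L(u)=\frac1{2\pi}\int_{\mathbb R}\frac{L(w)\,dw}{\cosh(u-w)} .
$$
A state is a finite, possibly empty, multiset $\m$ of integers $m_1\le\dots\le m_n$. We write $I_j=m_j+j-\frac{n+1}2$. The equations for real numbers $u_1,\dots,u_n$ and a bounded function $L\ge0$ on $\mathbb R$ are
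\begin{gather}
e^{L(u)}=1+e^{-r\cosh u}\prod_{j}\Big|\tanh\frac{u+ia-u_j}2\Big|^2\,e^{2\Re\P L(u+ia)},\label{T1}\\
r\sinh u_j+2\sum_l\arctan\frac{\sinh(u_j-u_l)}{\sin\gamma}+2\Im\P L(u_j-i\gamma)=2\pi I_j ,\label{T2}
\end{gather}
and the energy is
\begin{equation}
E_\m(r)=\sum_j\cosh u_j-\frac1{2\pi}\int_{\mathbb R}L(u)\cosh u\,du .\label{T3}
\end{equation}

We prove this prediction, together with its completeness, for a lattice regularization with positive nearest-neighbour weights. The regularization is the elliptic version of the Q-operator of \cite{D}, acting on a ring of $N$ sites. The results are the following.
\begin{itemize}
\item The joint spectrum of the Q-operators is simple, and the eigenvectors are in bijection with the finite multisets in $\mathbb Z/N$. Every eigenvalue obeys a periodic version of \eqref{T1}, \eqref{T2} with real $u_j$ (Proposition \ref{main}).
\item The free energy of the lattice model is the one predicted by the inversion relations, and the spectral gap is given by an elliptic modulus (Proposition \ref{free}).
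\item The system \eqref{T1}, \eqref{T2} has exactly one solution for every $\m$ and every $r>0$ (Proposition \ref{uniq}).
\item In the scaling limit the lattice levels converge to $E_\m(r)$, and there are no other levels. The torus partition function converges as well, and for all $r,r'>0$ (Proposition \ref{limit})
\begin{equation}
\sum_\m e^{-r'E_\m(r)}=\sum_\m e^{-rE_\m(r')} .\label{modular}
\end{equation}
\end{itemize}

The ground state equation and its connection with the Q-function are due to Al.~Zamolodchikov \cite{Zam} and Lukyanov \cite{Luk}. Bytsko and Teschner \cite{BT} constructed the Q-operator of a hyperbolic lattice sinh-Gordon model and found its Wronskian relation. Teschner \cite{T} obtained the equations for excited states and gave evidence for their completeness at large and small volume. As far as we know, the location of the zeros of the eigenvalues and the list of admissible quantum numbers have remained hypotheses. The rigorous work on non-compact chains has mainly concerned the unitarity of the separation of variables \cite{DKM,M}, which we do not use. Existence and uniqueness for ground state TBA equations are treated in \cite{FKS,HR}.

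Our lattice model is the master solution of Bazhanov and Sergeev \cite{BS}, who found its free energy from the inversion relations under an analyticity assumption. Elliptic Q-operators and their factorization appear in \cite{Zab,CDKK,DS}. Thus Propositions \ref{comm} and \ref{bax} are essentially known, and Proposition \ref{wr} is the elliptic analogue of the relation in \cite{BT}. We prove them in the form we need. The triangularity argument is that of \cite{PG,D}. The passage from a functional relation to an integral equation follows \cite{KP,Zam,T}, and the idea of following real roots from a solvable limit goes back to \cite{YY}.

Section 2 contains the functional relations, and Section 3 turns them into integral equations. In Section 4 we classify the spectrum. Section 5 is devoted to the equations \eqref{T1}, \eqref{T2}, and Section 6 to the scaling limit. Section 7 sums up and says what is left open.

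\section{The Q-operator and its functional relations}

Let $0<p<q<1$, $\rho=\sqrt{pq}$ and $\sigma=\sqrt{p/q}$. We use
$$
\theta(z)=\theta(z;p)=(z;p)_\infty(p/z;p)_\infty\ ;\quad
\Gamma(z)=\prod_{k,l\ge0}\frac{1-p^{k+1}q^{l+1}/z}{1-p^kq^lz},
$$
and the standard identities
\begin{gather*}
\theta(pz)=\theta(1/z)=-\theta(z)/z\ ;\quad \Gamma(qz)=\theta(z)\Gamma(z)\ ;\\
\Gamma(z)\Gamma(pq/z)=1\ ;\quad
\Gamma(z)\Gamma(1/z)=\frac1{\theta(z;p)\theta(1/z;q)} .
\end{gather*}
An exponent $\pm$ inside $\Gamma$ stands for the product over both signs. A spin is a point $x$ of the unit circle, identified with $x^{-1}$. The positive measure on spins and the weight of an edge are
$$
d\mu(x)=\frac{(p;p)_\infty(q;q)_\infty}{\Gamma(x^{\pm2})}\,\frac{dx}{4\pi i x}\ ;\quad W_t(x,y)=\Gamma(tx^\pm y^\pm).
$$
For $\rho<|t|<1$ the operator $\Q(t)$ acts in $L^2(\mu^{\otimes N})$ with the kernel
$$
K_t(x,y)=\prod_{i\in\mathbb Z/N}W_t(x_i,y_i)\,W_s(x_i,y_{i+1})\ ;\quad s=\rho/t .
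$$
The kernel is continuous, and it is positive for $\rho<t<1$. So $\Q(t)$ is compact, and it is the diagonal transfer matrix of a model on the square lattice.

\begin{prop}\label{comm}
The operators $\Q(t)$ have a common orthonormal eigenbasis. Every eigenvalue $\Lambda(t)$ is holomorphic, and for some $\lambda$ with $|\lambda|=1$
\begin{equation}
\Lambda(-t)=\pm\Lambda(t)\ ;\quad \overline{\Lambda(t)}=\lambda\,\Lambda(\bar s)\ ;\quad
\lim_{t\uparrow1}\Gamma(t^2)^{-N}\Lambda(t)=1 .\label{basic}
\end{equation}
\end{prop}
We use Spiridonov's transformation \cite{Sp}. Let $t_1\cdots t_8=p^2q^2$ and $c^2=pq/t_1t_2t_3t_4$. If the parameters of both integrals lie in the open unit disc, then
$$
\int\prod_{k=1}^8\Gamma(t_ky^\pm)\,d\mu=\prod_{1\le k<l\le4}\Gamma(t_kt_l)\Gamma(t_{k+4}t_{l+4})
\int\prod_{k=1}^4\Gamma(ct_ky^\pm)\Gamma(c^{-1}t_{k+4}y^\pm)\,d\mu .
$$
The kernel of $\Q(t)\Q(t')$ at $(x,z)$ is a product of $N$ such integrals. Their first four parameters are $tx_i^{\pm1},s'z_{i+1}^{\pm1}$ and their last four are $sx_{i-1}^{\pm1},t'z_i^{\pm1}$, where $s'=\rho/t'$. With $c=t'/t$ the transformation exchanges $t$ and $t'$. Since $\Gamma(t^2)\Gamma(s^2)=1$, its prefactor is $W_{\rho/c}(x_i,z_{i+1})W_{\rho c}(x_{i-1},z_i)$. These prefactors cancel around the ring because $W_{\rho/c}W_{\rho c}=1$. Hence the operators commute.

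From the kernel we read $\Q(t)^*=\Q(\bar s)U$ and $\Q(-t)=\Q(t)F$. Here $U$ is the cyclic shift and $F$ is the substitution $x\mapsto-x$, and both commute with $\Q$. So the family is normal, and the first two relations in \eqref{basic} follow.

Let $\chi_k(x)=x^k+x^{k-2}+\dots+x^{-k}$. The Poisson kernel for the measure $|1-y^2|^2dy/4\pi iy$ is
\begin{equation}
\frac{1-t^2}{(1-txy)(1-tx/y)(1-ty/x)(1-t/xy)}=\sum_{k\ge0}t^k\chi_k(x)\chi_k(y).\label{poisson}
\end{equation}
The measure $\Gamma(t^2)^{-1}W_t(x,y)d\mu(y)$ differs from the Poisson measure by a factor which is continuous up to $t=1$ and equals one at $t=1$, $y=x$. Also $W_\rho=1$. Therefore $\Gamma(t^2)^{-N}\Q(t)\psi\to\psi$ uniformly as $t\uparrow1$, for every continuous $\psi$. This shows that the operators have no common kernel, and it gives the last relation. $\square$

\medskip
Put $v=t^2/\rho$. We write $\Lambda(v)$ for the eigenvalue. Multiplication of $v$ by a positive number will mean multiplication of $t$ by its positive square root.

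\begin{prop}\label{bax}
For every eigenvalue there is a function $\tau$, holomorphic on $\mathbb C^*$, such that $\tau(pv)=(-pv)^{-N}\tau(v)$ and
\begin{equation}
\tau(v)\Lambda(v)=\theta(\sigma v)^N\Lambda(v/q)+(-v)^{-N}\theta(\sigma/v)^N\Lambda(qv).\label{TQ}
\end{equation}
\end{prop}
Set $\langle\alpha,\beta\rangle=\beta\,\theta(\alpha\beta)\theta(\alpha/\beta)$. The Weierstrass addition formula is the Pl\"ucker relation for this antisymmetric bracket. Hence $\langle\alpha,\beta\rangle=\det(\mathbf e(\alpha),\mathbf e(\beta))$ for some function $\mathbf e$ with values in $\mathbb C^2$.

Let $t_-=tq^{-1/2}$, $s_-=sq^{-1/2}$, $\alpha_i^\pm=t_-x_i^{\pm1}$ and $\beta_i^\pm=s_-x_i^{\pm1}$. For $\nu\in\{\pm\}^N$ let $S^\nu$ be the shift $x_i\mapsto q^{\nu_i/2}x_i$. With $K^0=\prod_iy_i^{-2}W_{t_-}(x_i,y_i)W_{s_-}(x_i,y_{i+1})$ we have
\begin{gather*}
S^\nu K_t=K^0\prod_i\langle\alpha_i^{\nu_i},y_i\rangle\langle\beta_i^{\nu_i},y_{i+1}\rangle,\\
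K_{tq^{1/2}}=K^0\prod_i\langle\alpha_i^+,y_i\rangle\langle\alpha_i^-,y_i\rangle\ ;\quad
K_{tq^{-1/2}}=K^0\prod_i\langle\beta_i^+,y_{i+1}\rangle\langle\beta_i^-,y_{i+1}\rangle .
\end{gather*}
Consider the $2\times2$ matrices
$$
\mathrm L_i=\sum_{\nu=\pm}\nu\,\langle\alpha_i^\nu,y_i\rangle\langle\beta_i^\nu,y_{i+1}\rangle\;
\mathbf e(\alpha_i^{-\nu})\det\big(\mathbf e(\beta_i^{-\nu}),\cdot\,\big).
$$
By Cramer's rule they are triangular:
\begin{align*}
\mathrm L_i\,\mathbf e(y_{i+1})&=\langle\alpha_i^+,\alpha_i^-\rangle\langle\beta_i^+,y_{i+1}\rangle\langle\beta_i^-,y_{i+1}\rangle\,\mathbf e(y_i),\\
\det\big(\mathbf e(y_i),\mathrm L_i\,\cdot\,\big)&=-\langle\beta_i^+,\beta_i^-\rangle\langle\alpha_i^+,y_i\rangle\langle\alpha_i^-,y_i\rangle\det\big(\mathbf e(y_{i+1}),\cdot\,\big).
\end{align*}
We compute $\operatorname{tr}\mathrm L_1\cdots\mathrm L_N$ from the definition and from the triangular form. We use $\langle\alpha_i^+,\alpha_i^-\rangle=t_-\theta(\sigma v)\theta(x_i^2)/x_i$ and $\langle\beta_i^+,\beta_i^-\rangle=s_-\theta(\sigma/v)\theta(x_i^2)/x_i$. The result is
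\begin{gather*}
\mathcal D(v)K_t=\theta(\sigma v)^NK_{tq^{-1/2}}+(-v)^{-N}\theta(\sigma/v)^NK_{tq^{1/2}},\\
\mathcal D(v)=\sum_\nu\prod_i\frac{\nu_ix_i\langle\beta_{i-1}^{-\nu_{i-1}},\alpha_i^{-\nu_i}\rangle}{t_-\,\theta(x_i^2)}\;S^\nu .
\end{gather*}
Each coefficient of $\mathcal D(v)$ depends on $v$ only through a factor $\prod_i\theta(c_i/v)$ with $\prod_i c_i=1$. So it has the quasi-periodicity required of $\tau$.

Take $|v|=1$. Since $\rho<q$, we have $|t_-|,|s_-|<1$. So an eigenfunction $\psi=\Lambda^{-1}\Q\psi$ is holomorphic in a domain which allows the shifts $S^\nu$, and the shifts may be applied under the integral. We obtain \eqref{TQ} with $\tau(v)=(\mathcal D(v)\psi)(x)/\psi(x)$, for a generic point $x$. $\square$

\medskip
Equation \eqref{TQ} continues $\Lambda$ meromorphically to all $v$. In the annulus $q\rho<|v|<1/q\rho$ the only poles are $v=\rho^{\pm1}$. By \eqref{basic} they have order $N$.

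\begin{prop}\label{wr}
Every eigenvalue satisfies
\begin{equation}
\Lambda(v/\rho)\Lambda(\rho v)-\rho^N\Lambda(v/\sigma)\Lambda(\sigma v)=\lambda^{-1}\big(\Gamma(v)\Gamma(1/v)\big)^N.\label{W}
\end{equation}
\end{prop}
Call the left side $X(v)$. By \eqref{basic} it is single-valued. Write \eqref{TQ} at $v$ and at $pv$, and eliminate $\tau$. This gives
$$
\theta(\sigma v)^NX(\sigma v)=(-\rho v)^{-N}\theta(\sigma/v)^NX(\rho v),
$$
that is, $X(qv)/X(v)=(-qv\,\theta(v)/\theta(qv))^N$. The right side of \eqref{W} obeys the same equation. So the ratio of the two sides is invariant under $v\mapsto qv$. In the annulus $q^{1/2}\le|v|\le q^{-1/2}$ the function $X$ has only a pole of order $2N$ at $v=1$. Hence the ratio is holomorphic, and therefore constant. Its value at $v=1$ is one by \eqref{basic}. $\square$

\section{Integral equations and real rapidities}

We define $h>0$, $\gamma\in(0,\pi/2)$ and an additive variable $u$ by
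$$
q=e^{-\pi\gamma/h}\ ;\quad p=e^{-\pi(\pi-\gamma)/h}\ ;\quad t=\rho^{1/2}e^{i\phi/2},\quad \phi=\pi(u+h)/h .
$$
From now on $\Lambda$ is a function of $u$. The annulus $\rho<|t|<1$ becomes the strip $|\Im u|<\pi/2$, with period $2h$. Division of $v=e^{i\phi}$ by $q$, $\sigma$, $\rho$ becomes the shift of $u$ by $-i\gamma$, $-ia$, $-i\pi/2$. The weights are positive on the segment $\Re u=-h$, and the point $u=-h$ is the isotropic one, $t=s$.

Introduce the functions
\begin{gather*}
B(u)=\tanh\frac u2\prod_{k\ge1}\tanh\frac{2hk+u}2\tanh\frac{2hk-u}2\ ;\quad \epsilon(u)=-N\log B(u+h)^2,\\
P(u)=\int_0^u\sum_{k\in\mathbb Z}\frac{dw}{\cosh(w+h+2hk)}\ ;\quad
\delta(u)=\int_0^u\sum_{k\in\mathbb Z}\Re\frac{dw}{\cosh(w+ia+2hk)} .
\end{gather*}
Here $B$ is $\sqrt\kappa\,\mathrm{sn}$ with a rescaled argument, where $\kappa=B(h)^2<1$ is the elliptic modulus of nome $pq$. We have $B(u+2h)=-B(u)$, $|B|=1$ on the boundary of the strip, and $B^2\le\kappa$ on $\mathbb R$. The functions $P$ and $\delta$ are odd and increasing, and both grow by $\pi$ over a period. For real $u$ we have $\arg B(u-i\gamma)=\delta(u)-\pi/2$, and the Fourier series
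\begin{align*}
\log B(u+h)^2&=\log\rho-\sum_{k\ge1}\frac{1-\rho^{2k}}{k(1+\rho^{2k})}(v^k+v^{-k}),\\
P(u)&=\frac{\pi u}{2h}+\sum_{k\ge1}\frac{2\sin k\phi}{k(\rho^k+\rho^{-k})}.
\end{align*}

Next we put
\begin{equation}
\log G(u)=\sum_{k\ge1}g_k(v^k+v^{-k})\ ;\quad g_k=\frac{1-\rho^{2k}}{k(1-p^k)(1-q^k)(\rho^k+\rho^{-k})}.\label{G}
\end{equation}
Since $kg_k\rho^{-k}=1+O(q^k)$, the function $G$ is meromorphic and has no zeros near the closed strip. Its only poles there are simple ones at $v=\rho^{\pm1}$. For real $u$ it satisfies
\begin{gather}
G(u+\tfrac{i\pi}2)G(u-\tfrac{i\pi}2)=\Gamma(v)\Gamma(1/v),\notag\\
\rho\,G(u+ia)G(u-ia)=\Gamma(v)\Gamma(1/v)B(u+h)^2,\label{Gid}\\
\arg\big[iv^{1/2}\theta(\sigma v)G(u-i\gamma)\big]=\pi+P(u).\notag
\end{gather}
These identities follow by comparing Fourier coefficients. One uses the series
$$
\log\Gamma(z)=\sum_{k\ge1}\frac{z^k-(pq/z)^k}{k(1-p^k)(1-q^k)}\ ;\quad
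\log\theta(z)=-\sum_{k\ge1}\frac{z^k+(p/z)^k}{k(1-p^k)}
$$
and the relations
\begin{gather*}
\rho^k+\rho^{-k}-\sigma^k-\sigma^{-k}=\rho^{-k}(1-p^k)(1-q^k),\\
g_k(q^{-k}-q^k)-\frac{\sigma^k-\rho^k}{k(1-p^k)}=\frac2{k(\rho^k+\rho^{-k})}.
\end{gather*}

The normalized eigenvalue $Z=\lambda^{1/2}\Lambda/G^N$ is holomorphic near the closed strip and real on $\mathbb R$. Relation \eqref{W} becomes
\begin{equation}
Z(u+\tfrac{i\pi}2)Z(u-\tfrac{i\pi}2)=1+Y(u)\ ;\quad Y(u)=B(u+h)^{2N}Z(u+ia)Z(u-ia).\label{ZY}
\end{equation}
On $\mathbb R$ we have $Y\ge0$, so $|Z|\ge1$ on the boundary of the strip. Hence $Z$ has finitely many zeros $u_1,\dots,u_n$ per period in the strip. We count them with multiplicity and choose them so that the set is stable under conjugation.

\begin{prop}\label{rep}
With $L=\log(1+Y)$ we have
\begin{gather}
Z(u)=\pm\prod_jB(u-u_j)\,e^{\P L(u)},\label{Z}\\
e^{L(u)}=1+e^{-\epsilon(u)}\prod_j|B(u+ia-u_j)|^2\,e^{2\Re\P L(u+ia)},\label{L1}\\
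0\le L\le-\log(1-\kappa^N).\label{Lb}
\end{gather}
\end{prop}
The product $\prod_jB(u-u_j)$ has the same zeros as $Z$. It has modulus one on the boundary, since the zeros are real or come in conjugate pairs. The logarithm of the modulus of the quotient is harmonic and periodic, with boundary values $L/2$. So is $\Re\P L$, because $\Re\P$ is half the Poisson operator of the strip. This proves \eqref{Z} and \eqref{L1}. By the maximum principle $|Z|^2\le e^{\|L\|_\infty}$ in the strip. Then $e^{\|L\|_\infty}\le1+\kappa^Ne^{\|L\|_\infty}$, which is \eqref{Lb}. $\square$

\begin{prop}\label{real}
Suppose that all the zeros satisfy $|\Im u_j|<\gamma$. Then they are real and simple. Order them so that $u_1<\dots<u_n<u_1+2h$. Then
\begin{equation}
2NP(u_j)+2\sum_l\delta(u_j-u_l)+2\Im\P L(u_j-i\gamma)=2\pi I_j ,\label{L2}
\end{equation}
where $I_j=m_j+j-\frac{n+1}2$ with integers $m_1\le\dots\le m_n\le m_1+N$.
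\end{prop}
For real $u$, equation \eqref{TQ} reads
$$
(iv^{1/2})^N\tau(v)\,G(u)^NZ(u)=2\Re\Phi(u)\ ;\quad
\Phi(u)=\big[iv^{1/2}\theta(\sigma v)G(u-i\gamma)\big]^NZ(u-i\gamma).
$$
The function $\Phi$ does not vanish on $\mathbb R$. Over a period the argument of its first factor grows by $\pi N$, by \eqref{Gid}. The argument of $Z(u-i\gamma)$ grows by $\pi n$, by the argument principle and reflection symmetry. Therefore $\Re\Phi$ has at least $N+n$ distinct zeros per period.

On the other hand $\tau\ne0$ has exactly $N$ zeros modulo $v\mapsto pv$, and $Z$ has $n$ zeros in the strip. So all zeros of $Z$ are real and simple. Moreover $\arg\Phi$ takes each value in $\frac\pi2+\pi\mathbb Z$ exactly once on $\mathbb R$, and hence takes these values in increasing order. By \eqref{Gid} and \eqref{Z}, the left side of \eqref{L2} is $2\arg\Phi(u_j)+\pi n$, for a suitable continuous branch of the argument. This gives $I_j\in\mathbb Z+\frac{n+1}2$ and $I_1<\dots<I_n<I_1+N+n$, as required. $\square$

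\medskip
If we replace $u_1$ by $u_1+2h$ and reorder, the integers become $(m_2,\dots,m_n,m_1+N)$. So the multiset of the residues $m_j$ modulo $N$ is well defined, and it determines the sequence $(m_j)$ up to such replacements. We call it the \emph{label} of the eigenvalue. There are $\binom{N+n-1}n$ possible labels with $n$ elements.

\section{The complete spectrum of the lattice model}

\begin{prop}\label{main}
Let $0<p<q<1$ and $N\ge1$. All zeros of every eigenvalue in the strip are real and simple, so that \eqref{Z}, \eqref{L1} and \eqref{L2} hold. Every finite multiset in $\mathbb Z/N$ is the label of exactly one vector of the eigenbasis. In particular the joint spectrum is simple.
\end{prop}
The \emph{type} of an eigenvector is its label if all its zeros are real. Otherwise it is the pair $(n,\text{non-real})$. We show that the number of basis vectors of each type does not depend on $(p,q)$, and then compute this number for small $p,q$.

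\medskip
{\bf Deformation.} We multiply wave functions by the square root of the density of $\mu^{\otimes N}$. Then $\Q(t)$ acts in a fixed space and is norm continuous in $(p,q)$. The same is true of the compact positive operator $\mathbf S=\int_0^{2h}\Q(u)^*\Q(u)\,du$. In the strip $\int_{\mathbb R}\log|\tanh\frac{u-u_j}2|\,du\ge-\pi^2/2$. So \eqref{Z} gives
$$
\int_0^{2h}\log|Z(u)|\,du\ge-n\pi^2/2 .
$$
Hence on eigenvectors with $n$ zeros $\mathbf S$ is bounded below by a positive constant, locally uniformly in $(p,q)$. Fix a smaller positive number which is not an eigenvalue of $\mathbf S$ at the given point. The spectral projector of $\mathbf S$ above this number has finite rank and is continuous near that point.

Consider a sequence of parameters converging to the given point. Along a subsequence, orthonormal eigenbases of these spectral subspaces converge to an orthonormal eigenbasis. The eigenvalues converge locally uniformly in the open strip. By \eqref{TQ} and quasi-periodicity the functions $\tau$ converge. By \eqref{TQ} again, the functions $Z$ converge uniformly near the closed strip. There are no zeros on its boundary, so the number of zeros is eventually equal to that of the limit, and the zeros converge.

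If the limit has a non-real zero, so do the nearby eigenvalues. If the limit has only real zeros, Proposition \ref{real} applies to the nearby eigenvalues, and their labels agree with that of the limit by continuity of \eqref{L2}. Thus the number of vectors of each type is locally constant, and hence constant.

\medskip
{\bf Reality for small nomes.} Take $p=q^2$, so that $\gamma=\pi/3$ and $a=\pi/6$, and let $q\to0$. Then $h\to0$. The product formula shows that $B\to0$ uniformly in $|\Im u|\le\gamma$. By \eqref{ZY} and the bound $|Z|^2\le(1-\kappa^N)^{-1}$, we get $|Y|<1$ in this region for all eigenvalues at once.

For $0<\Im u<\gamma$ the factor $\Lambda(u+\frac{i\pi}2)$ is holomorphic, and the right side of \eqref{W} is finite and nonzero. So a zero of $\Lambda$ at $u-\frac{i\pi}2$ would force $Y(u)=-1$. Therefore all zeros satisfy $|\Im u_j|\le a<\gamma$, and they are real by Proposition \ref{real}.

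\medskip
{\bf Counting for small nomes.} Put $\eta=\rho^{1/2}$, $t=\eta z$ and $s=\eta/z$ with $|z|=1$. On $\mathbb R$ we have $B(u)=2\eta\sin(\pi u/2h)(1+o(1))$ and $G\to1$. By \eqref{Z} and \eqref{Lb}, an eigenvalue with $n$ zeros has the form
\begin{equation}
\Lambda=c\,\eta^n\Big(\prod_j2\sin\frac{\pi(u-u_j)}{2h}+o(1)\Big)\ ;\quad|c|=1 .\label{small}
\end{equation}
The eigenvalues with more than $n$ zeros are $O(\eta^{n+1})$, uniformly.

The series for $\log\Gamma$ gives $K_t=\sum_k\eta^kK^{(k)}$ with $|K^{(k)}|\le C^k$. Here $K^{(k)}$ is a polynomial of degree at most $k$ in the variables $x_i+x_i^{-1}$, and also in the $y_i+y_i^{-1}$. As $q\to0$, its limit is read off from \eqref{poisson}, and $\mu$ tends to the measure in which the $\chi_k$ are orthonormal. Let $\Pi_n$ be the orthogonal projector on polynomials of degree at most $n$, and let $\mathrm E_n=\Pi_n-\Pi_{n-1}$. Then
$$
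(1-\Pi_n)\Q=O(\eta^{n+1})\ ;\quad \Q(1-\Pi_n)=O(\eta^{n+1})\ ;\quad
\eta^{-n}\mathrm E_n\Q\,\mathrm E_n\to\mathbf K_n(z).
$$
We regard the vector $\prod_i\chi_{k_i}(x_i)$ as a configuration with $k_i$ particles at the site $i$. The top component of $\chi_k\chi_l$ is $\chi_{k+l}$. So \eqref{poisson} gives
$$
\mathbf K_n(z)=\sum_{k=0}^nz^{n-2k}e_k\ ;\quad e_0=1,
$$
where $e_k$ is the sum over all ways of moving $k$ indistinguishable particles by one site in a fixed direction. This is the phase model; compare \cite{KS}.

The $e_k$ have a cyclic vector. To see this, start with all particles at one site, and record the distances travelled as a partition with at most $n$ parts, each at most $N-1$. In $N-1$ steps no particle goes around the ring, and $e_k$ adds vertical strips of size $k$. By the Pieri rule, the product of the $e_k$ over the column lengths of a partition produces this partition plus partitions lower in the dominance order.

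We claim that the projector on the eigenvectors with $n$ zeros is $\mathrm E_n+o(1)$. Assume this for all smaller numbers of zeros, and let $\psi$ be a unit eigenvector with $n$ zeros. By \eqref{small} we can choose $z$ with $|\Lambda|\ge C^{-1}\eta^n$. Then $(1-\Pi_n)\psi=O(\eta)$. By orthogonality to the earlier eigenvectors, $\psi=\mathrm E_n\psi+o(1)$.

Suppose that there were fewer than $\operatorname{rank}\mathrm E_n$ such eigenvectors. Then some unit vector $\xi$ orthogonal to all eigenvectors with at most $n$ zeros would satisfy $\xi=\mathrm E_n\xi+o(1)$. We would have $\Q\xi=O(\eta^{n+1})$, and also $\mathrm E_n\Q\xi=\eta^n(\mathbf K_n(z)\mathrm E_n\xi+o(1))$. This is impossible, since $\mathbf K_n(z)$ is invertible for generic $z$. The claim follows.

So there are $\binom{N+n-1}n$ eigenvectors with $n$ zeros. Along a subsequence they converge to an orthonormal eigenbasis of $\mathbf K_n(z)$. Because of the cyclic vector, the limiting eigenvalues are pairwise distinct. They have leading term $z^n$, so by \eqref{small} they are determined by the limits $\phi_j$ of $\pi u_j/h$. In the limit \eqref{L2} becomes the nondegenerate linear system
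$$
N\phi_j+\sum_l(\phi_j-\phi_l)=2\pi I_j .
$$
Hence different eigenvectors have different labels. The numbers of eigenvectors and of labels agree, so each label occurs once. $\square$

\begin{prop}\label{free}
Let $\Lambda_\emptyset$ be the eigenvalue with the empty label. It is the largest in modulus throughout the open strip, and at each point of the open strip
$$
\log|\Lambda_\emptyset(u)|=N\log|G(u)|+O(\kappa^N)\qquad(N\to\infty).
$$
At the isotropic point every eigenvalue with $n$ zeros satisfies $|\Lambda|\le\kappa^{n/2}|\Lambda_\emptyset|$. The ratio of the second largest modulus to the largest one tends to $\sqrt\kappa$ as $N\to\infty$.
\end{prop}
The logarithm of the right side of \eqref{L1} defines a monotone map on the set \eqref{Lb}. It is a contraction with constant $\kappa^N$, since $L\mapsto2\Re\P L(\cdot+ia)$ is convolution with a probability density. The product over $j$ is at most one. Hence $L\le L_\emptyset$ for every eigenvalue, and \eqref{Z} gives $|\Lambda|\le\prod_j|B(u-u_j)|\,|\Lambda_\emptyset|$. The asymptotic formula follows from \eqref{Lb}. For the label $\{0\}$, equation \eqref{L2} gives $u_1\to0$. So the corresponding ratio tends to $B(h)=\sqrt\kappa$. $\square$

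\medskip
Thus the partition function per site of a row is $G$, given by \eqref{G}. This is the solution of the inversion relations found in \cite{BS}.

\section{The TBA equations have a unique solution}

\begin{prop}\label{uniq}
For every $r>0$ and every $\m$, the system \eqref{T1}, \eqref{T2} has exactly one solution.
\end{prop}
Fix real $u_1,\dots,u_n$. As in Section 3, a bounded solution of \eqref{T1} satisfies $0\le L\le-\log(1-e^{-r})$. On this set the equation is a contraction with constant $e^{-r}$. So $L$ is unique and depends smoothly on $r$ and the $u_j$.

Now \eqref{T2} is a system of $n$ equations on $\mathbb R^n$. The terms other than $r\sinh u_j$ are bounded together with their first derivatives, uniformly for $r$ bounded away from zero. Hence the solutions are bounded locally uniformly in $r$. For large $r$ the left side is a strongly monotone map, so there is exactly one solution. It remains to prove that the Jacobian is nonzero at every solution, for then the number of solutions does not depend on $r$.

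\medskip
{\bf The Baxter equation.} Define
$$
Q(u)=\exp\Big(-\frac{r\cosh u}{2\cos a}+\P L(u)\Big)\prod_j\tanh\frac{u-u_j}2 .
$$
By \eqref{T1}, $e^L=1+Q(u+ia)Q(u-ia)$. So $L$ is holomorphic in a thin strip around $\mathbb R$, where it decays faster than any exponential. It follows that $Q$ is holomorphic near the closed strip $|\Im u|\le\pi/2$, and near $\mathbb R$
\begin{equation}
Q(u+\tfrac{i\pi}2)Q(u-\tfrac{i\pi}2)=1+Q(u+ia)Q(u-ia).\label{QW}
\end{equation}
At a solution the $u_j$ are distinct, because the $I_j$ are. Equations \eqref{T2} give $Q(u_j+i\gamma)+Q(u_j-i\gamma)=0$. Put $\gamma'=\pi-\gamma$ and
$$
T(u)=\begin{cases}
\dfrac{Q(u+i\gamma)+Q(u-i\gamma)}{Q(u)},&|\Im u|\le a,\\[3mm]
\dfrac{Q(u-i\gamma)}{Q(u)}+\dfrac{Q(u-2ia)}{Q(u-i\gamma')}+\dfrac1{Q(u)Q(u-i\gamma')},&a\le\Im u\le\frac\pi2 .
\end{cases}
$$
By \eqref{QW} the two expressions agree on $\Im u=a$, and $T(u)=T(u-i\gamma')$ on $\Im u=\pi/2$. So $T$ extends to an entire function with period $i\gamma'$.

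Suppose that $(c_j)\ne0$ is a real null vector of the Jacobian, and denote the derivative along it by a dot. Then $\dot T$ is entire and periodic too. We have $\dot Q=fQ$, where
\begin{equation}
f(u)=-\sum_j\frac{c_j}{\sinh(u-u_j)}+\P\dot L(u)=C_\pm e^{\mp u}+O(e^{-3|\Re u|})\quad(\Re u\to\pm\infty),\label{f}
\end{equation}
uniformly in the closed strip. The function
$$
J(u)=i\,Q(u+\tfrac{i\gamma}2)Q(u-\tfrac{i\gamma}2)\big[f(u+\tfrac{i\gamma}2)-f(u-\tfrac{i\gamma}2)\big]
$$
is holomorphic near $|\Im u|\le\gamma/2$, is real on $\mathbb R$, and tends to zero at both ends of this strip. It satisfies
\begin{equation}
2\Im J(x+\tfrac{i\gamma}2)=Q(x)^2\,\dot T(x)\qquad(x\in\mathbb R).\label{J}
\end{equation}
We have $J\ne0$, since $f$ has a real pole and no pole on the line $\Im u=\gamma$. Also $\dot T\ne0$. Otherwise $J$ would extend to an entire function with period $i\gamma$, and Liouville's theorem would give $J=0$. We obtain a contradiction by studying
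$$
M(x)=\int_{-\gamma'/2}^{\gamma'/2}\log|\dot T(x+iy)|\,dy+\int_{-\gamma/2}^{\gamma/2}\log|J(x+iy)|\,dy .
$$

\medskip
{\bf Upper bound.} Let $\varrho=r\cosh x/(2\cos a)$. For large $|x|$ we have $\log|Q(x+iy)|=-\varrho\cos y+O(1)$. For $0\le y\le\gamma'/2$ each term in the formulas for $T$ is at most $C\exp\varrho(\cos y-\cos(y+\gamma))$ in modulus. Indeed, $\cos(y-\gamma)\ge\cos(y+\gamma)$ and $\cos(y+2\gamma)\le\cos y$ in this range. Differentiation multiplies each term by a combination of values of $f$. The case $y<0$ follows by conjugation.

The exponential factors contribute $2\varrho\sin\gamma$ to the first integral in $M$ and $-2\varrho\sin\gamma$ to the second. They cancel. Since $\gamma+\gamma'=\pi$, formula \eqref{f} gives, for large $|x|$,
\begin{equation}
M(x)\le-\pi|x|+C\ ;\qquad M(x)\le-3\pi x+C\quad\text{if }x>0\text{ and }C_+=0 .\label{M}
\end{equation}

\medskip
{\bf Monotonicity.} Let $\omega(x)=-\arg J(x+\frac{i\gamma}2-i0)$. It is continuous except for downward jumps by multiples of $\pi$ at the zeros of $J$ on this line. Let $\mathcal N(x)$ be a counting function of the real zeros of $\dot T$. Apply Green's formula to the two integrals in $M$. The first has no boundary term, by periodicity. The result is that $M'+2\omega-2\pi\mathcal N$ is nondecreasing.

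By \eqref{J}, the integer part $\lfloor\omega/\pi\rfloor$ can increase only where $\dot T$ changes sign. So $\mathcal N-\lfloor\omega/\pi\rfloor$ is nondecreasing off a discrete set. Adding the two statements, we see that
$$
D(x)=M'(x)+2\pi\{\omega(x)/\pi\}
$$
is nondecreasing almost everywhere, where the braces denote the fractional part.

The limits $D(\pm\infty)$ are the limits of the averages of $D$ over $[0,x]$ and $[-x,0]$. By \eqref{M} we have $D(-\infty)\ge\pi$. If $C_+=0$, then \eqref{M} gives $D(+\infty)\le-3\pi+2\pi<0$. If $C_+\ne0$, then \eqref{f} gives $\omega(x)=\frac r2\sinh x+\mathrm{const}+o(1)$ as $x\to+\infty$. In this case the average of $\{\omega/\pi\}$ tends to $\frac12$, and $D(+\infty)\le-\pi+\pi=0$. In both cases $D(+\infty)<D(-\infty)$, which is the required contradiction. $\square$

\medskip
The comparison $L\le L_\emptyset$ holds here as well. Therefore $E_\m(r)-E_\emptyset(r)\ge n$ for all $r$. In every volume the gap is at least the mass.

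\section{The scaling limit}

Keep $\gamma$ fixed, and let $h,N\to\infty$ in such a way that
$$
r_N=8Ne^{-h}\to r>0 .
$$
Then $p,q\to1$, and the correlation length of Proposition \ref{free} stays proportional to $N$. The dimensionless energy of an eigenvector is defined at the isotropic point:
$$
\mathcal E=-2N\log\frac{|\Lambda(-h)|}{G(-h)^N}.
$$
The partition function of the isotropic model on the $N\times M$ torus is $\mathcal Z_{N,M}=\operatorname{tr}(\Q\Q^*)^M$, with $\Q=\Q(u=-h)$.

\begin{prop}\label{limit}
For every $\m$, the energy $\mathcal E$ of the eigenvector with label $\m\bmod N$ tends to $rE_\m(r)$. For every constant $C_0$ there is a finite set of multisets $\m$ which accounts, for all large $N$, for all eigenvectors with $\mathcal E\le C_0$. If also $8Me^{-h}\to r'>0$, then
$$
G(-h)^{-2NM}\mathcal Z_{N,M}\longrightarrow\sum_\m e^{-r'E_\m(r)}<\infty .
$$
Consequently \eqref{modular} holds.
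\end{prop}
By \eqref{Z},
\begin{equation}
\mathcal E=\sum_j\epsilon(u_j)-\frac N\pi\int_{-h}^hP'(w)L(w)\,dw .\label{E}
\end{equation}
The product formula gives $\epsilon(u)=4N\sum_k\operatorname{artanh}e^{-|u+h+2hk|}$. Hence $\epsilon(u)$ and $2NP'(u)$ both tend to $r\cosh u$, locally uniformly. For $|u|\le h$ we have
\begin{equation}
\epsilon(u)\ge r_N\cosh u\ge4Ne^{|u|-h}\ ;\quad 2NP'(u)\le\epsilon(u)\ ;\quad N|P(u)|\le C\epsilon(u).\label{est}
\end{equation}
Here and below $C$ does not depend on $N$ or on the eigenvector. Since $\kappa^N=e^{-\epsilon(0)}\le e^{-r_N}$, Proposition \ref{rep} gives $L\le Ce^{-\epsilon}$. Thus the integrand in \eqref{E} satisfies
\begin{equation}
NP'(w)L(w)\le Ce^{-\frac12r_N\cosh w}\qquad(|w|\le h).\label{dom}
\end{equation}

\medskip
{\bf Convergence of each level.} Fix $\m$. For large $N$, Proposition \ref{main} provides an eigenvector whose zeros satisfy \eqref{L2} with these integers $m_j$. The second and third terms of \eqref{L2} are bounded, so the $u_j$ stay bounded. By \eqref{L1} the functions $L$ are uniformly bounded and locally equicontinuous.

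Pass to a convergent subsequence. Locally uniformly we have $B(u)\to\tanh(u/2)$ and $\delta(u)\to\arctan(\sinh u/\sin\gamma)$. By dominated convergence, \eqref{L1} and \eqref{L2} become \eqref{T1} and \eqref{T2}. Proposition \ref{uniq} identifies the limit, so the whole sequence converges. Now \eqref{E} and \eqref{dom} give $\mathcal E\to rE_\m(r)$.

\medskip
{\bf A uniform bound.} For an arbitrary eigenvector choose $-h\le u_1<\dots<u_n<h$. This assigns to it a multiset $\m$ of integers. The assignment is injective, and for fixed $\m$ and large $N$ it agrees with the choice just made. Put $H=\sum_j\epsilon(u_j)$. Then $\mathcal E\ge H-C$ and $H\ge nr_N$.

Let $\zeta(u)=\pi\operatorname{sgn}u-2\delta(u)$. This function is odd. Since $\delta(h)=\pi/2$, the definition of $\delta$ gives $\zeta(u)\ge-Ce^{u-2h}$ for $0<u<2h$. Equation \eqref{L2} can be written as
$$
2\pi m_j=2NP(u_j)+2\Im\P L(u_j-i\gamma)-\sum_{l\ne j}\zeta(u_j-u_l).
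$$
Multiply by $\operatorname{sgn}m_j$, which is nondecreasing in $j$, and sum over $j$. The last term contributes
$$
-\sum_{j>l}(\operatorname{sgn}m_j-\operatorname{sgn}m_l)\,\zeta(u_j-u_l)\le C\Big(\sum_je^{|u_j|-h}\Big)^2 .
$$
Together with \eqref{est} this yields
\begin{equation}
n+\sum_j|m_j|\le C\,(H+H^2/N^2).\label{count}
\end{equation}
The second statement of the proposition follows.

\medskip
{\bf The partition function.} We have
$$
G(-h)^{-2NM}\mathcal Z_{N,M}=\sum e^{-(M/N)\mathcal E},
$$
where the sum is over the eigenbasis and $M/N\to r'/r$. By \eqref{count}, the terms with $H\le N^2$ are bounded by $C\exp(-c\sum_j(1+|m_j|))$ with some $c>0$. This is summable over all multisets, so dominated convergence applies to them. The terms with $H>N^2$ add up to at most
$$
Ce^{-cN^2}\sum_n\binom{N+n-1}ne^{-cn}=Ce^{-cN^2}(1-e^{-c})^{-N}\longrightarrow0 .
$$

Finally, $\mathcal Z_{N,M}$ is an integral over spins at the points $(i+\frac12,k)$ and $(i,k+\frac12)$ of the torus $\mathbb R^2/(N\mathbb Z\times M\mathbb Z)$, with $i,k\in\mathbb Z$. Every diagonal edge carries the same weight $W_{\sqrt\rho}$. Exchanging the two axes gives $\mathcal Z_{N,M}=\mathcal Z_{M,N}$, and in the limit we obtain \eqref{modular}. $\square$

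\section{Conclusions}

The Baxter equation determines the whole spectrum of the elliptic chain, without a pseudovacuum and without separation of variables. Positivity in the Wronskian relation keeps the zeros of an eigenvalue away from the boundary of the strip. A winding count in the Baxter equation keeps them on the real line. The states form the Fock space of $N$ bosonic modes. In the scaling limit they become the Fock space of one massive particle, with the sinh-Gordon energies \eqref{T3} in every volume.

Some questions are not settled here. We have excluded the self-dual point $b=1$, where $p=q$. Uniqueness was proved for the continuum equations only; on the lattice we showed that each label belongs to one eigenvalue, which solves \eqref{L1} and \eqref{L2}. Our convergence theorem concerns the spectrum and the partition function. It does not construct correlation functions, and it does not identify the limit with the probabilistic sinh-Gordon model of \cite{GGV}.

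\end{document}
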